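\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\e}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\bv}{\mathbf v}
\newcommand{\am}{\mathfrak a}
\newcommand{\sE}{\mathsf E}

\begin{document}

\title{Sharp Strichartz estimates on subextremal Kerr black hole backgrounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global-in-time Strichartz estimates for the wave equation on every Kerr space-time with $|a|<M$. There is no loss of derivatives, and the sharp exponents are included. The range of $a$ is optimal. The main step is an exponentially decaying $L^{3/2}\to L^3$ bound for the propagator near the trapped set. It replaces the pointwise dispersive estimate, which fails because of conjugate points.
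\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to show that the Strichartz estimates of Minkowski space remain true, in spite of trapping, on every subextremal Kerr black hole.

We first recall the flat estimates. If $\Box u=f$ in $\R\times\R^3$ and $\nabla$ is the space-time gradient, then
\[
\|\nabla u\|_{L^{p_1}\dot H^{-\rho_1,q_1}}\lesssim\|\nabla u(0)\|_{L^2}+\|f\|_{L^{p_2'}\dot H^{\rho_2,q_2'}}
\]
whenever both $(\rho_i,p_i,q_i)$ are \emph{Strichartz pairs}, meaning that
\begin{equation}\label{pairs}
\frac1p+\frac3q=\frac32-\rho,\qquad \frac1p+\frac1q\le\frac12,\qquad 2<p\le\infty,\quad 2\le q<\infty;
\end{equation}
see \cite{KT}. As in \cite{MT}, we leave $q=\infty$ aside. A pair is \emph{sharp} if $1/p+1/q=1/2$. The estimates for sharp pairs imply all the others by Sobolev embedding. The limiting case $p=2$ is false.

In Boyer--Lindquist coordinates the Kerr wave operator is given by
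\[
\varrho^2\Box_g=\partial_r\Delta\partial_r-\frac1\Delta\big((r^2+a^2)\partial_t+a\partial_\phi\big)^2+\Delta_{\Sp^2}+2a\partial_t\partial_\phi+a^2\sin^2\theta\,\partial_t^2,
\]
where $\varrho^2=r^2+a^2\cos^2\theta$ and $\Delta=r^2-2Mr+a^2=(r-r_+)(r-r_-)$. To cross the event horizon $r=r_+$ we replace $t$ and $\phi$ by
\[
t+\int_{r_*}^r\chi_*\frac{2Mr}{\Delta}\,dr,\qquad \phi+\int_{r_*}^r\chi_*\frac a\Delta\,dr,
\]
keeping the same names. Here $r_*>r_+$ is close to $r_+$, and the cutoff $0\le\chi_*\le1$ equals $1$ near $\{r\le r_+\}$ and vanishes for $r\ge r_*$. The metric is then smooth across the horizon and the slices $t=const$ are space-like.

Fix $r_-<r_0<r_+$ and let $\M=\{t\ge0,\ r\ge r_0\}$. Its boundary $\Sigma^+=\M\cap\{r=r_0\}$ is space-like. We identify $(r,\omega)$ with $r\omega\in\R^3$, and measure functions on $\{r\ge r_0\}$ by the infimum of the norms of their extensions to $\R^3$. The energies are
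\[
E[u](t)=\int_{r\ge r_0}|\nabla u(t)|^2\,r^2drd\omega,\qquad E[u](\Sigma^+)=\int_{\Sigma^+}|\nabla u|^2\,dtd\omega,
\]
and we always take $u(0)\in\dot H^1$. Our main result is the following.

\begin{theorem}\label{main}
Let $|a|<M$ and let $u$ solve $\Box_gu=f$ in $\M$. Then for all Strichartz pairs $(\rho_1,p_1,q_1)$ and $(\rho_2,p_2,q_2)$, sharp or not,
\begin{equation}\label{mainest}
E[u](\Sigma^+)+\sup_{t\ge0}E[u](t)+\|\nabla u\|^2_{L^{p_1}\dot H^{-\rho_1,q_1}}\lesssim E[u](0)+\|f\|^2_{L^{p_2'}\dot H^{\rho_2,q_2'}}.
\end{equation}
\end{theorem}

For nonsharp pairs, \eqref{mainest} was proved by Marzuola, Metcalfe, Tataru and Tohaneanu \cite{MMTT} when $a=0$, and by Tohaneanu \cite{To}, building on \cite{TT}, when $|a|\ll M$. Both papers combine a local energy estimate having a logarithmic loss at the trapped set with Strichartz estimates on unit time intervals. The loss is then absorbed in a Sobolev embedding, which is not possible for sharp pairs. To our knowledge the sharp estimates are new even for $a=0$, and the nonsharp ones are new when $a$ is not small.

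Local energy decay in the whole range $|a|<M$ is due to Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRSR}; see also \cite{MS,HK}. We use it in the inhomogeneous form given in \cite{DHRT}. Near infinity we rely on the theorem of Metcalfe and Tataru \cite{MT}. The normal hyperbolicity of the trapped set was established in \cite{WZ} for small $a$ and by Dyatlov \cite{Dy} for $|a|<M$.

The condition $|a|<M$ cannot be relaxed. This is a simple consequence of the Gaussian beam construction of Sbierski \cite{Sb}.

\begin{proposition}\label{extremal}
Let $|a|=M$, and take the energy over $\{r\ge M\}$. There is no constant $C$ such that $\sup_{t \geq 0}E[u](t)\le CE[u](0)$ for all solutions of $\Box_gu=0$.
\end{proposition}

As in \cite{MMTT,To}, the linear estimates apply to the energy critical equation.

\begin{theorem}\label{nlw}
Let $|a|<M$. If $E[u](0)$ is small enough, then the Cauchy problem for $\Box_gu=\pm u^5$ has a unique solution in $\M$ with $u\in L^5L^{10}$. For every Strichartz pair, the left side of \eqref{mainest} is $\lesssim E[u](0)$.
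\end{theorem}

We now describe the proof of Theorem~\ref{main}. Burq, Guillarmou and Hassell \cite{BGH} observed, for the Schr\"odinger equation, that a logarithmic loss in the local energy is offset by Strichartz estimates on logarithmically long time intervals. We follow this scheme, which is also used in \cite{La,HSTZ}. In \cite{BGH} the long time estimates come from a pointwise dispersive bound, which relies on negative curvature near the trapped set. No such bound is available here. Already for $a=0$, the rays on the photon sphere refocus after every half revolution.

However, only one of the two transversal directions refocuses, while the other one expands exponentially. We decompose the propagator at frequency $h^{-1}$ and time $T$ according to the distance $\mu$ to the caustics. The kernel of each piece is bounded roughly by $h^{-2}e^{-cT}\mu^{-5/6}$. Rays cross the caustics transversally in time, so its space-time $L^2$ norm is roughly $\mu^{1/2}$. These bounds interpolate to an $L^{3/2}\to L^3$ estimate which is summable in both $\mu$ and $T$, and which has the scaling of the sharp pair $(p,q)=(6,3)$. A second interpolation gives all other sharp pairs.

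Section~\ref{sec:flow} treats the geodesic flow, Section~\ref{sec:le} the local energy estimates, and Section~\ref{sec:log} the propagator on logarithmic time scales. Theorem~\ref{main} is proved in Section~\ref{sec:str}, and the other two statements in Section~\ref{sec:last}.

\section{The null geodesic flow}\label{sec:flow}

\subsection{The trapped set}
Let $\tau,\xi_r,\xi_\theta,\Phi$ be dual to the Boyer--Lindquist coordinates. The principal symbol of $-\varrho^2\Box_g$ is $\Delta\xi_r^2-F+K$, where
\[
F=\frac{W^2}\Delta,\qquad W=(r^2+a^2)\tau+a\Phi,\qquad K=\xi_\theta^2+\Big(\frac\Phi{\sin\theta}+a\tau\sin\theta\Big)^2.
\]
The quantities $\tau,\Phi,K$ are conserved. The facts in this subsection are known, see \cite{Dy}. We include the short proofs in the form that we need.

\begin{lemma}\label{unimodal}
For fixed $(\tau,\Phi)$, either $F\equiv0$, or $F$ has at most one critical point in $(r_+,\infty)$, which is a nondegenerate minimum. At nonzero null covectors $F>0$.
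\end{lemma}

\begin{proof}
With $e(r)=r^2+a^2-2r\Delta/(r-M)$ we have
\[
\partial_rF=-\frac{2(r-M)}{\Delta^2}W(\tau e+a\Phi),\qquad e'=-2r+\frac{2M\Delta}{(r-M)^2}<0 .
\]
The case $\tau=0$ is clear. If $\tau\neq0$, a zero of $W$ is simple and gives a nondegenerate minimum. At any other critical point
\begin{equation}\label{crit}
W=\frac{2r\tau\Delta}{r-M},
\end{equation}
so $\partial_r^2F=-2(r-M)\Delta^{-2}\tau We'>0$. Thus all critical points are strict minima, and there is at most one. Finally, $F=0$ at a null covector forces $\xi_r=K=0$. Then $0=W=\tau\varrho^2$, and the covector vanishes.
\end{proof}

The trapped null covectors are those with $\xi_r=\partial_rF=0$. They satisfy $\tau\ne0$, \eqref{crit} and $K=F$. The inequality $|W-\tau\varrho^2|\le|a|\sqrt K$ then confines their radii to a compact subset of $(r_+,\infty)$. We fix compact intervals $I_0\Subset I\subset(r_+,\infty)$ with these radii in the interior of $I_0$. A second requirement on $I_0$ is stated in Section~\ref{sec:le}, and $r_*$ is taken to the left of $I$.

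Let $dx=dr/\sqrt\Delta$, with dual variable $\xi=\sqrt\Delta\,\xi_r$. Near $\{r\in I\}$ the operator $\Delta^{1/4}\varrho^2\Box_g\Delta^{-1/4}$ equals
\begin{equation}\label{L}
L=\partial_x^2-\frac1\Delta\big((r^2+a^2)\partial_t+a\partial_\phi\big)^2+\Delta_{\Sp^2}+2a\partial_t\partial_\phi+a^2\sin^2\theta\,\partial_t^2+V(x).
\end{equation}
Outside a neighbourhood of this region we modify $r(x)$ so that it is nondecreasing, larger than $r_+$, and constant for large $|x|$, and we cut off $V$. Then $L$ is a wave operator on $\R\times Y$, where $Y=\R_x\times\Sp^2$. We write $\gamma=(z,\zeta)$ for points of $T^*Y\setminus0$.

The characteristic set of $L$ consists of two cones $\tau=-H_\pm(z,\zeta)$. Let $H$ be either of $H_\pm$. It is homogeneous of degree one, and $H_{\zeta\zeta}$ is semidefinite with kernel $\R\zeta$. We denote its flow by $\kappa_t$, and regard $\tau=-H$, $F$ and $K$ as functions on $T^*Y\setminus0$. Then
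\[
\dot x=2\beta\xi,\qquad\dot\xi=\beta\,\partial_xF,\qquad \beta=\big(\partial_\tau(K-F)\big)^{-1}\neq0,
\]
where $\partial_xF$ is taken at fixed $(\tau,\Phi)$. The function $\Lambda=(\tau^2+K)^{1/2}\approx|\zeta|$ is conserved. The trapped set is
\[
\Gamma=\{\xi=\partial_xF=0,\ r\in I\}.
\]

For $(\tau,\Phi)$ close to its values on $\Gamma$, let $x_0(\tau,\Phi)$ be the minimum point of $F$. We write $F-F(x_0)=X^2$ with $X(x,\tau,\Phi)$ smooth for all $x\in\R$ and $\beta X_x\ge0$. Then $\vp_\pm=\xi\pm X$ satisfy
\begin{equation}\label{phipm}
\dot\vp_\pm=\pm\nu\vp_\pm,\qquad\nu=2\beta X_x\ge0 .
\end{equation}
Near $\Gamma$ we have $\nu\ge\nu_0>0$ and $\Gamma=\{\vp_+=\vp_-=0\}$. On $\Gamma$ we have $H_\xi=\dot\xi=0$, so $\partial_\xi\vp_\pm=1$ and $\{\vp_+,\vp_-\}\ne0$. In particular $\Gamma$ is a symplectic submanifold of dimension four. For small $\e_1$ we define the neighbourhood
\[
\Omega=\{|\vp_\pm|\le\e_1,\ 1/4\le\Lambda\le4\}.
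\]
All of this is symmetric under time reversal, which exchanges $\vp_+$ and $\vp_-$.

\begin{lemma}\label{flow}
a) An orbit which leaves $\Omega$ never returns to it.

b) The time spent by an orbit in a compact subset of $\{r\in I\}\setminus\Gamma$ is bounded uniformly in the orbit.

c) For each $\e>0$ we have $\|d\kappa_t|_{T\Gamma}\|\lesssim_\e e^{\e|t|}$, in any dilation invariant metric.
\end{lemma}

\begin{proof}
a) By \eqref{phipm} the orbit leaves through $|\vp_+|=\e_1$, and $|\vp_+|$ never decreases.

b) We have $\xi^2=F-K$, so by Lemma~\ref{unimodal} the function $x(t)$ changes direction at most once. Its variation within a bounded interval is therefore bounded. On the compact set $(\dot x,\ddot x)\ne0$, so each visit contributes a definite amount to this variation within unit time.

c) Along the Hamilton flow of $\xi^2-F+K$, the function $n=\cos\theta$ solves
\[
n''=-4kn-8a^2\tau^2n^3,\qquad k=K-2a\tau(\Phi+a\tau).
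\]
On $\Gamma$, \eqref{crit} gives $k=\tau^2\big(2r^2+4Mr\Delta(r-M)^{-2}\big)>0$. Hence the only equilibrium is $n=0$. The Hamilton fields of $H$ and $\Phi$ on $\Gamma$ commute, and the second does not vanish. They are dependent only if $n$ is constant, that is, on the equatorial orbits.

Any other orbit has positive oscillator energy, so it stays in a compact set where $dH$ and $d\Phi$ are independent. These forms are invariant, and their common kernel is spanned by the two invariant Hamilton fields. Thus $d\kappa_t$ grows at most linearly. Near an equatorial orbit we use the coordinates $(n,n',\phi,\Phi)$ on $\Gamma$. The variation of $n$ is a harmonic oscillation, that of $\Phi$ is constant, and that of $\phi$ grows at most linearly.

It follows that each point has a neighbourhood on which $\|d\kappa_j|_{T\Gamma}\|<e^{\e j}$ for some integer $j\geq 1$. Since $\Gamma$ is compact modulo dilations, concatenating these bounds proves the claim for $t>0$. Negative times are similar.
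\end{proof}

\subsection{Orbits which stay close to the trapped set}
We parametrize long orbits by data at both ends, in the manner of Shilnikov \cite{Sh}. In these variables all derivatives grow at an arbitrarily small exponential rate. Given $\e>0$ we set
\[
R=e^{\e T}.
\]
Exponents denoted by $C$ never depend on $\e$ or $T$, whereas implicit constants may depend on $\e$. Let $\mathcal O_T$ be the set of points whose orbit stays in $\Omega$ during $[0,T]$.

\begin{proposition}\label{gen}
For each small $\e>0$ there are $\e_1>0$ and $T_0$ such that the following holds for $T\ge T_0$.

a) Given $C_1$, there is a partition of unity on $\mathcal O_T$ with $O(R^C)$ terms, whose derivatives of order $j$ are $O(e^{CjT})$, such that any two orbits starting in $\mathcal O_T$ in the support of one term stay within $R^{-C_1}$ of each other during $[0,T]$.

b) Let $\gamma_0\in\mathcal O_T$. There are coordinates $y=(y_1,y')=(x,y_2,y_3)$ near its base point, taken from a bounded family, with dual variables $\eta=(\eta_1,\eta')$ satisfying $\eta_2=0$ and $|\eta_3|\approx1$ at $\gamma_0$, and with the following property. Let $w=(y_1,\eta')$, and let $\mathcal B$ be the ball of radius $R^{-C}$ centered at $(T,z(\kappa_T\gamma_0),w(\gamma_0))$. There is a function $G(t,z,w)$ on $\mathcal B$ such that, along all orbits which stay within $R^{-C'}$ of that of $\gamma_0$ and for $|t-T|\le R^{-C'}$, the relation $(z,\zeta)=\kappa_t(y,\eta)$ is given by
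\begin{equation}\label{graph}
\zeta=G_z,\qquad \eta_1=-G_{y_1},\qquad y'=G_{\eta'},\qquad G_t=-H(z,G_z).
\end{equation}
Setting $d=\partial_{\eta_2}^2G$, we have on $\mathcal B$
\begin{gather}
|\partial^\alpha G|\lesssim_\alpha R^{C(1+|\alpha|)},\qquad |\det G_{zw}|\lesssim R^Ce^{-\nu_0T},\label{Gbounds}\\
|(\partial_t+H_\zeta(z,G_z)\cdot\partial_z)d|\gtrsim R^{-C},\label{transv}\\
\begin{aligned}
|w-w'|&\lesssim e^{CT}|G_z(t,z,w)-G_z(t,z,w')|,\\
|z-z'|&\lesssim e^{CT}|G_w(t,z,w)-G_w(t,z',w)|.
\end{aligned}\label{inj}
\end{gather}
\end{proposition}

\begin{proof}
{\bf Step 1: the linearized flow.} Near $\Gamma$ we use coordinates $(\vp_+,\vp_-,c)$, where $c$ is a smooth retraction onto $\Gamma$. We give $\Gamma$ the metric $\int_{-s}^se^{-2\e|t|}|d\kappa_t\bv|^2dt$. If $s$ is large, Lemma~\ref{flow}(c) shows that the flow changes lengths in this metric at a rate at most $2\e$.

Let $\bv=(\delta\vp_+,\delta\vp_-,\delta c)$ solve the linearized equation with forcing term $\mathbf e$, along an orbit in $\Omega$. We call $\bv$ a Jacobi field if $\mathbf e=0$. For small $\e_1$,
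\begin{align*}
\tfrac d{dt}\delta\vp_\pm&=\pm\nu\,\delta\vp_\pm+O(\e_1|\bv|+|\mathbf e|),\\
\big|\tfrac d{dt}|\delta c|\big|&\le3\e|\delta c|+O(|\delta\vp_+|+|\delta\vp_-|+|\mathbf e|).
\end{align*}
Integrate the equation for $\delta\vp_+$ backward from $T$ and the other two forward from $0$. Take suprema with the weight $e^{-4\e t}$, where $4\e<\nu_0$. The $\e_1|\bv|$ terms are absorbed if $\e_1$ is small, and we obtain
\begin{equation}\label{basic}
\max_{[0,T]}|\bv|\lesssim R^C\big(|\delta\vp_-(0)|+|\delta\vp_+(T)|+|\delta c(0)|+\max|\mathbf e|\big).
\end{equation}
By symmetry, $\delta c(0)$ may be replaced by $\delta c(T)$. Since \eqref{basic} gives uniqueness for a linear problem with six boundary conditions, that problem is also solvable.

The same differential inequalities, with $\mathbf e=0$, hold for the difference of two orbits in $\Omega$, if $|\delta c|$ is read as a distance in $\Gamma$. Hence so does \eqref{basic}. A partition of unity at scale $R^{-C}$ in the six variables $(\vp_-(0),\vp_+(T),c(0))$ now proves (a).

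Differentiating $\vp_\pm(T)=\exp(\pm\int_0^T\nu)\,\vp_\pm(0)$ shows that Jacobi fields satisfy
\begin{equation}\label{tiny}
|\delta\vp_+(0)|+|\delta\vp_-(T)|\lesssim Te^{-\nu_0T}\max|\bv|.
\end{equation}
Moreover $\vp_+-\vp_-=2X(x,\tau,\Phi)$, and $\delta\tau$, $\delta\Phi$ are constant in time. Therefore $|\delta\vp_+(T)|\lesssim|\delta\vp_-(T)|+|\delta x(T)|+|\bv(0)|$. We insert this in \eqref{basic} and absorb $\delta\vp_-(T)$ by \eqref{tiny}, which is possible for small $\e$ and large $T$. This yields the first of the bounds
\begin{equation}\label{oneend}
\max|\bv|\lesssim R^C(|\bv(0)|+|\delta x(T)|),\qquad\max|\bv|\lesssim R^C(|\bv(T)|+|\delta x(0)|).
\end{equation}
The second follows by time reversal.

{\bf Step 2: the coordinates.} Let $\mathcal L$ be the Lagrangian space of values $\bv(0)$ of Jacobi fields along the orbit of $\gamma_0$ with $\delta z(T)=0$. By \eqref{tiny} and \eqref{oneend}, $|\delta\vp_+(0)|\ll|\bv(0)|$ on $\mathcal L$. As $\partial_\xi\vp_+\approx1$, the angle between $\mathcal L$ and $\partial_\xi=\partial_{\eta_1}$ is bounded from below.

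Take coordinates $y'$ on $\Sp^2$, centered at the base point, in which $\eta_2=0$ at $\gamma_0$. Then $|\eta_3|\approx1$, because $\xi$ is small. If $y_3$ is replaced by $y_3+j|y'|^2/2$, the space $\{\delta w=0\}$ of the new coordinates is
\[
\mathcal L_j=\{\delta y_1=0,\ \delta\eta'=j\eta_3\,\delta y'\}.
\]
Any Lagrangian not containing $\partial_{\eta_1}$ is transversal to one of $\mathcal L_0,\mathcal L_1,\mathcal L_2$. Indeed, nonzero vectors in the three intersections would have nonzero components $\delta y'\in\R^2$, and by isotropy these would be pairwise orthogonal. By compactness, we can choose $j$ so that $\mathcal L$ and $\mathcal L_j$ are uniformly transversal.

Let $\bv$ be any Jacobi field, and let $\bv'$ be one with $\bv'(0)\in\mathcal L$. Their symplectic product, computed at time $T$, is $O(R^C|\delta z(T)||\bv'(0)|)$ by \eqref{oneend}. Since $\mathcal L$ is Lagrangian, $\operatorname{dist}(\bv(0),\mathcal L)\lesssim R^C|\delta z(T)|$. Also $\operatorname{dist}(\bv(0),\mathcal L_j)\lesssim|\delta w(0)|$. Transversality bounds $\bv(0)$, and then \eqref{oneend} bounds $\bv$. A forcing term can be removed by means of \eqref{basic}. Thus
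\begin{equation}\label{bvp}
\max|\bv|\lesssim R^C\big(|\delta z(T)|+|\delta w(0)|+\max|\mathbf e|\big).
\end{equation}

{\bf Step 3: the generating function.} View $\{r\in I\}$ as a shell in $\R^3$, let $\mathcal H$ be the Hamilton field, and consider the map
\[
(\gamma,\vartheta)\mapsto\big(\dot\gamma-\vartheta\mathcal H(\gamma),\ z(\gamma(T)),\ w(\gamma(0)),\ \vartheta\big)
\]
from $C^1([0,T];\R^6)\times\R$ to $C([0,T];\R^6)\times\R^7$. Its derivatives are bounded uniformly in $T$. By \eqref{bvp}, its differential at the given orbit and $\vartheta=1$ has an inverse of norm $O(R^C)$. The inverse function theorem, after rescaling, provides an inverse on a ball of radius $R^{-C}$, with derivatives of order $j$ of size $O(R^{Cj})$.

Taking $\vartheta=t/T$, we have parametrized the nearby orbits by $(t,z,w)\in\mathcal B$. They lie in a slightly larger neighbourhood, where Step 1 still applies. Since $\kappa_t$ preserves $\zeta\cdot dz$, the function $G=y'\cdot\eta'$ satisfies \eqref{graph}. It is homogeneous of degree one in $\eta'$ and obeys the first bound in \eqref{Gbounds}. The bounds \eqref{inj} hold because $\kappa_{\pm t}$ has Lipschitz constant $O(e^{CT})$.

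{\bf Step 4: the remaining bounds.} Vary $w$ at fixed $(t,z)$. By \eqref{tiny}, the final value of $\delta\vp_-$, which is $\partial_\zeta\vp_-\cdot G_{zw}\delta w$, has size $O(R^Ce^{-\nu_0T}|\delta w|)$. Since $|\partial_\zeta\vp_-|\approx1$, this bounds the determinant in \eqref{Gbounds}.

Differentiating the last equation in \eqref{graph} twice gives
\[
(\partial_t+H_\zeta\cdot\partial_z)d=-\langle H_{\zeta\zeta}G_{z\eta_2},G_{z\eta_2}\rangle .
\]
For variations of $\eta'$ at fixed $(t,z,y_1)$, the second bound in \eqref{oneend} gives $|\delta\eta'|\lesssim R^C|G_{z\eta'}\delta\eta'|$. By homogeneity $G_{z\eta'}\eta'=\zeta$. Taking $\delta\eta'=(1,0)-s\eta'$ with $s\in\R$, we see that $G_{z\eta_2}$ is at distance $\gtrsim R^{-C}$ from $\R\zeta=\ker H_{\zeta\zeta}$. This proves \eqref{transv}.
\end{proof}

\section{Log-loss local energy estimates}\label{sec:le}

Fix a large radius $r_1$. In this section solutions vanish for $t\ll0$, sources are supported in $\{r\le r_1\}$, and all norms are taken over $t\in\R$ and $r_0\le r\le r_1$.

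Our starting point is the local energy estimate of \cite{DRSR}, in the form stated in \cite[\S1.1.2 and Appendix D]{DHRT}. For $|a|<M$, if the compact interval $I_0\subset(r_+,\infty)$ is large enough, it gives
\begin{equation}\label{blackbox}
\|\nabla u\|^2_{L^2(r\notin I_0)}+\|u\|^2_{L^2}\lesssim\int(|\nabla u|+|u|)|\Box_gu|+\|\Box_gu\|_{L^2}^2 .
\end{equation}
This is our second requirement on $I_0$. The cited estimate is for $r_0$ close to $r_+$. It extends to all $r_0>r_-$ by the energy inequality with $r$ as the time variable.

Let $m(s)=\log^{1/2}(2+|s|)$. We define
\begin{align*}
\|u\|_{LE}&=\|\nabla u\|_{L^2(r\notin I_0)}+\|m(D_t)^{-1}\nabla u\|_{L^2(r\in I)}+\|u\|_{L^2},\\
\|f\|_{LE^*}&=\inf\big(\|f_0\|_{L^2}+\|m(D_t)f_1\|_{L^2}+\|m(D_z)f_1\|_{L^2}\big).
\end{align*}
The infimum is over all decompositions $f=f_0+f_1$ with $f_0=0$ for $r\in I_0$ and $f_1$ supported in $\{r\in I\}$.

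\begin{theorem}\label{thm:le}
For $|a|<M$, the forward solution of $\Box_gu=f$ satisfies $\|u\|_{LE}\lesssim\|f\|_{LE^*}$.
\end{theorem}

Related estimates, with finer microlocal weights, were proved in \cite{MMTT,To} for $|a|\ll M$. We use one result from \cite[\S3.1]{MMTT}, contained in the three pointwise lemmas of Case 4 there. Suppose that $Q$ is bounded in $C^\infty$ and has a uniformly nondegenerate minimum, that $\psi$ is supported near the minimum point, and that $\psi''+\lambda^2Q\psi=f$ with $\lambda\gg1$. Then
\begin{equation}\label{wkb}
\lambda\|(\lambda^{-1}+|Q|)^{1/4}\psi\|_{L^\infty}\lesssim\|(\lambda^{-1}+|Q|)^{-1/4}f\|_{L^1}.
\end{equation}

\begin{lemma}\label{ode}
Let $\psi\in H^1$ be supported where $r$ lies in a fixed compact subset of the interior of $I$. If $L\psi=f_0+f_1$ with $f_0=0$ for $r\in I_0$, then
\[
\|\nabla\psi\|_{L^2}\lesssim\|m(D_t)f_0\|_{L^2}+\|m(D_t)^2f_1\|_{L^2}+\|\psi\|_{L^2}.
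\]
\end{lemma}

\begin{proof}
Take the Fourier transform in $t$. Expand in the joint eigenfunctions of $D_\phi$ and $-\Delta_{\Sp^2}+2a\tau D_\phi+a^2\tau^2\sin^2\theta$, and call the eigenvalues $\Phi$ and $K$. Then $K\ge\inf_\theta(\Phi/\sin\theta+a\tau\sin\theta)^2$, so $(\tau,\Phi,K)$ is a value of the symbols with these names. With $\lambda^2=\tau^2+K$ and $Q=\lambda^{-2}(F-K)$, each coefficient solves
\[
\psi''+\lambda^2Q\psi=f-V\psi,\qquad f=f_0+f_1.
\]
It suffices to show that, in $L^2(dx)$,
\begin{equation}\label{odegoal}
\|\psi'\|+\lambda\|\psi\|\lesssim m(\tau)\|f_0\|+m(\tau)^2\|f_1\|+\|\psi\|.
\end{equation}

Let $x_0$ be a minimum point of $F$ over $\{r\in I\}$. By Lemma~\ref{unimodal}, $(x-x_0)Q'\ge0$ there. The multiplier $2(x-x_0)\bar\psi'+\bar\psi$ controls $\int2|\psi'|^2+\lambda^2(x-x_0)Q'|\psi|^2$, and then the multiplier $Q\bar\psi$ controls $\lambda^2\int Q^2|\psi|^2$. We obtain
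\begin{equation}\label{mult}
\|\psi'\|^2+\lambda^2\int\big(Q^2+(x-x_0)Q'\big)|\psi|^2dx\lesssim\|f\|^2+\|\psi\|^2.
\end{equation}
The weight can vanish in the interior only where $Q=Q'=0$, that is, at a point of the trapped set. By compactness, \eqref{mult} proves \eqref{odegoal} unless $\lambda$ is large and $(\tau/\lambda,\Phi/\lambda,K/\lambda^2)$ is close to a value taken on the trapped set.

In that case $|\tau|\approx\lambda$, the minimum $x_0$ is nondegenerate, and $|Q|\approx1$ for $r\notin I_0$. By \eqref{mult} we may localize $\psi$ near $x_0$. The resulting error is supported where $|Q|\approx1$ and has size $O(\|f\|+\|\psi\|)$. Since $\int(\lambda^{-1}+|Q|)^{-1/2}dx\lesssim\log\lambda$, the bound \eqref{wkb} and Cauchy--Schwarz give
\[
\lambda\|\psi\|\lesssim(\log\lambda)^{1/2}\|f_0\|+\log\lambda\,(\|f_1\|+\|\psi\|).
\]
The last term is absorbed, and \eqref{odegoal} follows.
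\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:le}]
By density we may take $f_0,f_1$ smooth and compactly supported. Applying \eqref{blackbox} to $\partial_t^ju$ and $\partial_\phi u$, and using the equation, we see that $u\in H^1$.

Let $u_j$ be the part of $u$ at time frequency $\approx2^j$, with $u_0$ containing the low frequencies. The bound \eqref{blackbox} holds for $u_j$, as one sees by approximating the convolution kernel in $L^1$ by compactly supported ones. Put $m_j=m(2^j)$ and
\begin{gather*}
\alpha_j=\|\nabla u_j\|_{L^2(r\notin I_0)}+\|u_j\|_{L^2},\qquad \beta_j=m_j^{-1}\|\nabla u_j\|_{L^2(r\in I)},\\
N_j=\|f_{0,j}\|_{L^2}+m_j\|f_{1,j}\|_{L^2}.
\end{gather*}
Apply Lemma~\ref{ode} to $\Delta^{1/4}\chi(r)u_j$, where $\chi=1$ near $I_0$. This gives $\beta_j\lesssim\alpha_j+N_j$. On the other hand, \eqref{blackbox} gives $\alpha_j^2\lesssim(\alpha_j+\beta_j)N_j+N_j^2$. Hence $\alpha_j+\beta_j\lesssim N_j$, and we sum the squares.
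\end{proof}

\section{Strichartz estimates on logarithmic time scales}\label{sec:log}

In this section we work on $Y$. All symbol bounds are uniform in $x$, and $\Psi^k$ denotes the operators of order $k$.

\subsection{Half waves}
We can write $L=N^2(D^2-L_0)$, where $D=D_t+\varpi D_\phi$ and the functions $N>0$ and $\varpi$ do not depend on $(t,\phi)$. The spatial operator $L_0$ is elliptic, and both $L_0$ and $\varpi D_\phi$ are symmetric for the measure $N^2dxd\omega$. Let $\sE=(L_0+C)^{1/2}$ and $P_\pm=\varpi D_\phi\pm\sE$. These operators are self-adjoint, and $P_\pm$ has principal symbol $H_\pm$. The functions $v_\pm=\sE^{1/2}\psi\mp\sE^{-1/2}D\psi$ satisfy
\[
(D_t+P_\pm)v_\pm=C_0v_\mp\mp\sE^{-1/2}N^{-2}L\psi+\Psi^{-1}v,\qquad C_0=[\varpi D_\phi,\sE^{1/2}]\sE^{-1/2}.
\]
We remove the term $C_0v_\mp$ by adding $\mp\frac12\sE^{-1}C_0v_\mp$ to $v_\pm$. The correction is cut off at low frequencies, so that this substitution is invertible. We then apply an invertible operator with principal symbol $\Lambda^{1/2}$. This only changes the $\Psi^{-1}$ term, since $\{H,\Lambda\}=0$.

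The resulting vector $v=(v_+,v_-)$ and the vector $(\nabla\psi,\psi)$ are obtained from each other by operators of order zero, and
\begin{equation}\label{system}
(D_t+P)v=\Theta L\psi+\mathcal Rv,\qquad P=\operatorname{diag}(P_+,P_-),\quad\Theta\in\Psi^0,\quad\mathcal R\in\Psi^{-1}.
\end{equation}

Let $U(t)=e^{-itP}$. We argue with one component at a time. For a small constant $\delta_0$ and $0<h\le1$ set
\[
T_h=1+\delta_0\log(1/h).
\]
An $h$-dependent function $b$ is called \emph{tame} if $|\partial^\alpha b|\lesssim_\alpha h^{-C\delta_0(1+|\alpha|)}$, with $C$ independent of $\delta_0$. Tame symbols supported in $\{\Lambda\approx1\}$ have the usual semiclassical calculus, and $\|\Op(b)\|\lesssim\sup|b|+h^{1/3}$. For $|t|\le T_h+2$, Egorov's theorem \cite{BR,Zw} states that
\begin{equation}\label{egorov}
U(-t)\Op(b)U(t)=\Op(b\circ\kappa_t+hb')+O(h^\infty),
\end{equation}
where $b\circ\kappa_t$ and $b'$ are tame and supported in $\kappa_{-t}(\supp b)$.

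\subsection{The estimates}
We use the letter $A$ for semiclassical operators $\Op(\sigma)$ with $\sigma\in C_0^\infty(T^*Y\setminus0)$ supported in $\{r\in I\}$. We use $B$ if in addition $\supp\sigma\cap\Gamma=\emptyset$.

\begin{proposition}\label{logtime}
If $\delta_0$ is small, $J$ is an interval of length at most $T_h$, and $(\rho,p,q)$ is a sharp Strichartz pair, then
\begin{equation}\label{logest}
h^\rho\|AU(t)f\|_{L^p(J;L^q)}+\|BU(t)f\|_{L^2(J;L^2)}\lesssim\|f\|_{L^2}.
\end{equation}
\end{proposition}

The heart of the matter is the next bound.

\begin{proposition}\label{key}
There are $\Omega$, $T_0$ and $c>0$ such that, if $\delta_0$ is small and $\sigma$ is supported in the interior of $\Omega$, then
\[
\|AU(\pm t)A^*f\|_{L^3([T,T+2]\times Y)}\lesssim h^{-2/3}e^{-cT}\|f\|_{L^{3/2}},\qquad T_0\le T\le T_h.
\]
\end{proposition}

We first use it to prove Proposition~\ref{logtime}.

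\begin{proof}[Proof of Proposition~\ref{logtime}]
We may assume that $h$ is small, $p<\infty$ and $J=[0,T_h]$. By \eqref{egorov},
\[
\int_JU(-t)B^*BU(t)\,dt=\Op\Big(\int_J|\sigma|^2\circ\kappa_t\,dt\Big)+O(h^{1/2}).
\]
The symbol is tame, and it is bounded by Lemma~\ref{flow}(b). This proves the bound for $B$.

On intervals of unit length the bound for $A$ is the local Strichartz estimate \cite{MSS}. Suppose that $\sigma$ is supported away from $\Gamma$. On a short interval $J'$, the local estimate bounds $h^\rho\|AUf\|_{L^p(J';L^q)}$ by $\|BUf\|_{L^2(J';L^2)}+O(h^\infty)\|f\|_{L^2}$, where $B$ has a slightly larger support. As $p>2$, these bounds can be added. After a partition of unity and a rescaling of $h$, it remains to treat $\sigma$ supported in the interior of $\Omega$.

For unit intervals $J_j=[j,j+1]$ consider the blocks
\[
Z_{jk}F(t)=1_{J_j}(t)\int_{J_k}AU(t-s)A^*F(s)\,ds .
\]
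By the local estimate, $\|Z_{jk}\|_{L^{p'}L^{q'}\to L^pL^q}\lesssim h^{-2\rho}$ for every sharp pair. If $|j-k|>T_0+1$, Proposition~\ref{key} and Minkowski's inequality give
\[
\|Z_{jk}\|_{L^1L^{3/2}\to L^3L^3}\lesssim h^{-2/3}e^{-c|j-k|}.
\]
Since $Z_{jk}^*=Z_{kj}$, the same bound holds from $L^{3/2}L^{3/2}$ to $L^\infty L^3$. By interpolation it holds from $L^{6/5}L^{3/2}$ to $L^6L^3$. This is the sharp pair $(1/3,6,3)$.

Any sharp pair with $2<p<\infty$ lies between this one and another sharp pair. Interpolating again, we get
\[
\|Z_{jk}\|_{L^{p'}L^{q'}\to L^pL^q}\lesssim h^{-2\rho}e^{-c_p|j-k|},\qquad c_p>0.
\]
We sum using Young's inequality and $p'\le p$, and conclude by the $TT^*$ argument.
\end{proof}

Duality and the Christ--Kiselev lemma \cite{CK} turn \eqref{logest} into an inhomogeneous estimate. Suppose that
\[
(D_t+P)v=A_2f+B_2f_0+f_1\quad\text{on }J,\qquad|J|\le T_h,
\]
with zero initial data. Since $p_2'<2<p_1$, for any two sharp pairs we have
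\begin{equation}\label{duhamel}
\|v\|_{L^\infty L^2}+h^{\rho_1}\|A_1v\|_{L^{p_1}L^{q_1}}\lesssim h^{-\rho_2}\|f\|_{L^{p_2'}L^{q_2'}}+\|f_0\|_{L^2L^2}+\|f_1\|_{L^1L^2}.
\end{equation}
If $f_0=0$, the right side also controls $\|B_1v\|_{L^2L^2}$.

\subsection{Proof of Proposition~\ref{key}}
By symmetry we consider positive times, and we may assume that $h$ is small. Take $\Omega$ and $T_0$ from Proposition~\ref{gen}. The parameter $\e$ is fixed at the end of the proof, and $\delta_0$ after it. Note that $e^T\lesssim h^{-\delta_0}$.

{\bf Step 1: localization.} Let $C_1$ be large. We split $[T,T+2]$ into $O(R^{C_1})$ windows and relabel, so that $|t-T|\le R^{-C_1}$. Let $\tilde\sigma$ be supported in $\Omega$ and equal to $1$ near $\supp\sigma$. By \eqref{egorov},
\[
AU(t)A^*=AU(t)\Op\big(\tilde\sigma\cdot(\tilde\sigma\circ\kappa_T)\big)A^*+O(h^\infty).
\]
By Lemma~\ref{flow}(a) the middle symbol is supported in $\mathcal O_T$. We decompose it into $O(R^C)$ bounded tame symbols $b$ using Proposition~\ref{gen}(a). The operators $A$ and $A^*$ are bounded on Lebesgue spaces. It therefore suffices to prove, on each window, that
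\begin{equation}\label{goal}
\|U(t)\Op(b)f\|_{L^3_{t,z}}\lesssim h^{-2/3}R^Ce^{-\nu_0T/6}\|f\|_{L^{3/2}},
\end{equation}
and then to choose $\e$ so small that all the factors $R^C$ together are at most $e^{\nu_0T/12}$.

We use the coordinates $y$ and the function $G$ attached to a point of $\supp b$. Since $C_1$ is large, the part of the graph of $\kappa_t$ over $\supp b$ is given by \eqref{graph}, and it projects into a concentric ball $\mathcal B'$ much smaller than $\mathcal B$.

{\bf Step 2: an oscillatory integral.} Let $\F$ be the unitary semiclassical Fourier transform in $y'$. We claim that $U(t)\Op(b)=\T(t)\F+O(h^\infty)$, where
\begin{equation}\label{fio}
\T(t)f(z)=h^{-3/2}\int e^{iG(t,z,w)/h}\am(t,z,w)f(w)\,dw
\end{equation}
and $\am$ is tame and supported in $2\mathcal B'$.

For a tame symbol $b'$ supported in $\supp b$, possibly depending on $t$, let $k_{b'}(t,z,w)$ be the kernel of $U(t)\Op(b')\F^{-1}$. Its $L^2$ norm is a Hilbert--Schmidt norm, so it is $O(h^{-3/2-C\delta_0})$.

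Multiplying $k_{b'}$ by a function of $z$, or applying $hD_z$, amounts to composing on the left with a pseudodifferential operator. By the equation the same is true of $hD_t$, up to the term $k_{hD_tb'}$. The corresponding operations in $w$ amount to composing on the right. By \eqref{egorov}, each operation multiplies $b'$ by the value of its symbol on the graph of $\kappa_t$, up to $h$ times a tame symbol. This extends to multiplication by a tame function of $(t,z,w)$, by writing it as a Fourier integral in $(z,w)$.

It follows that $k_{b'}=O(h^\infty)$ outside $\frac32\mathcal B'$. Moreover, by \eqref{graph}, each of the operators
\[
hD_t-G_t,\qquad hD_z-G_z,\qquad hD_w-G_w
\]
maps $k_{b'}$ to $hk_{b''}+O(h^\infty)$, for another such symbol $b''$. Iterating, we bound the derivatives of order $j$ of $h^{3/2}e^{-iG/h}k_b$ in $L^2$ by $h^{-C\delta_0(1+j)}$. The claim follows by Sobolev embedding.

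We also need the size of the amplitude, namely
\begin{equation}\label{amp}
|\am|^2\lesssim|\det G_{zw}|,\qquad\text{hence}\qquad|\am|\lesssim\am_*:=R^Ce^{-\nu_0T/2}.
\end{equation}
To prove this, fix $(t,z_0,w_0)$ and apply $\T(t)$ to $f=e^{-iG(t,z_0,w)/h}1_{\{|w-w_0|\le h^{1/2}\}}$. Consider the ellipsoid $|G_{wz}(t,z_0,w_0)(z-z_0)|\le c'h^{1/2}$, with $c'$ small. By \eqref{inj} its diameter is $O(h^{1/2-C\delta_0})$. For $z$ in the ellipsoid the phase in \eqref{fio}, combined with that of $f$, varies by $O(c')$ over $\supp f$. Thus $|\T(t)f|\gtrsim|\am(t,z_0,w_0)|-h^{1/3}$ on a set of measure $\approx h^{3/2}|\det G_{zw}|^{-1}$. Now \eqref{amp} follows, since $\|\T(t)\|_{L^2\to L^2}\lesssim1$, $\|f\|_{L^2}^2\approx h^{3/2}$ and $|\det G_{zw}|\gtrsim h^{C\delta_0}$.

{\bf Step 3: decomposition near the caustics.} Write $\T=\sum_\mu\T_\mu$, where $\T_\mu$ has amplitude $\am\chi(d/\mu)$ and $\mu$ runs over dyadic values with $h^{1/2}\le\mu\lesssim R^C$. The cutoff $\chi$ is supported in $\{1/2\le|s|\le2\}$, except for the smallest value $\mu=h^{1/2}$, when it is supported in $\{|s|\le2\}$. We will show that
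\begin{align}
\|\T_\mu\F\|_{L^2\to L^2_{t,z}}^2&\lesssim R^C\mu,\label{L2}\\
\|\T_\mu\F\|_{L^1\to L^\infty_{t,z}}&\lesssim
\begin{cases}h^{-2}R^C\am_*\,\mu^{-5/6},&\mu>h^{1/2},\\ h^{-2}\am_*\,\mu^{-1},&\mu=h^{1/2}.\end{cases}\label{Linf}
\end{align}
By interpolation, the $L^{3/2}\to L^3_{t,z}$ norm of $\T_\mu\F$ is then $O(h^{-2/3}R^C\am_*^{1/3}\mu^{1/18})$ in the first case and $O(h^{-2/3}R^C\am_*^{1/3})$ in the second. Summing in $\mu$ gives \eqref{goal}.

{\bf Step 4: proof of \eqref{L2}.} The kernel of $\T_\mu^*\T_\mu$ is an integral in $(t,z)$ with phase $G(t,z,w')-G(t,z,w)$. If $|w-w'|\ge h^{2/5}$, we integrate by parts in $z$. By \eqref{inj} each step gains $h^{1-2/5-1/2-C\delta_0}$, so this part is $O(h^\infty)$.

We may thus insert a cutoff to $|w-w'|\lesssim h^{2/5}$. Write the phase as $(w'-w)\cdot\Xi$, where $\Xi=\int_0^1G_w(t,z,w+s(w'-w))\,ds$. By \eqref{inj} we can use $\Xi$ in place of $z$, and the inverse map $z(t,w,w',\Xi)$ is tame. The kernel becomes $h^{-3}\int e^{i(w'-w)\cdot\Xi/h}\mathcal A\,d\Xi$, where $\mathcal A(w,w',\Xi)$ is the product of the cutoff and
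\[
\int\frac{\bar\am(t,z,w)\,\am(t,z,w')}{|\det\partial_z\Xi|}\,\chi\Big(\frac{d(t,z,w)}\mu\Big)\chi\Big(\frac{d(t,z,w')}\mu\Big)\,dt.
\]
The quotient is tame, and it is bounded by \eqref{amp}.

When $w=w'$, the curve $t\mapsto z(t,w,w',\Xi)$ is the projection of an orbit, by \eqref{graph}. In general its velocity is $H_\zeta+O(h^{2/5-C\delta_0})$. If it meets the support, it stays in $\mathcal B$ throughout the window. By \eqref{transv} we may therefore take $s=d(t,z,w)/\mu$ as the variable of integration. The integral becomes
\[
\mu\int\mathcal A_0\,\chi(s)\,\chi\Big(s+\frac{(w'-w)\cdot\mathcal A_1}\mu\Big)ds,
\]
with $\mathcal A_0,\mathcal A_1$ tame and $|\mathcal A_0|\lesssim R^C$. Hence $|\mathcal A|\lesssim R^C\mu$. Each derivative in $(w,w')$ costs at most $h^{-1/2-C\delta_0}$, and each derivative in $\Xi$ at most $h^{-1/10-C\delta_0}$.

Rescale $w,w'$ by $h^{7/10}$ and $\Xi$ by $h^{3/10}$. This removes $h$ from the phase, and every derivative of $\mathcal A$ now gains $h^{1/5-C\delta_0}$. So all derivatives are $O(R^C\mu)$, and the Calder\'on--Vaillancourt theorem gives \eqref{L2}.

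{\bf Step 5: proof of \eqref{Linf}.} The kernel of $\T_\mu\F$ is a constant multiple of
\[
h^{-5/2}\iint e^{i(G-y'\cdot\eta')/h}\,\am\,\chi(d/\mu)\,d\eta_2\,d\eta_3 .
\]
The case $\mu=h^{1/2}$ follows by taking absolute values. Otherwise we fix all variables except $\eta_2$. The phase $\Psi(\eta_2)$ satisfies $\Psi''=d$.

We control the number of its critical points by polynomial approximation, as in \cite{Yo}. Split the range of $\eta_2$ into $O(R^C\mu^{-1/3})$ intervals. By \eqref{Gbounds} we can arrange that on each of them $\Psi''$ differs from a quadratic polynomial by a function whose supremum and total variation are at most $\mu/10$. The set where the modulus of this polynomial lies in $[\mu/4,3\mu]$ contains the support of $\chi(d/\mu)$, and it consists of $O(1)$ intervals. On each such interval $J$ we have $|\Psi''|\gtrsim\mu$, and $\chi(d/\mu)$ has variation $O(1)$.

Let $\eta_*$ be the point of $J$ where $|\Psi'|$ is smallest, so that $|\Psi'|\gtrsim\mu|\eta_2-\eta_*|$. By van der Corput's lemma, on any subinterval $J'$ at distance $l$ from $\eta_*$,
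\[
\Big|\int_{J'}e^{i\Psi/h}\chi(d/\mu)\,d\eta_2\Big|\lesssim\min\Big\{\Big(\frac h\mu\Big)^{1/2},\frac h{\mu l}\Big\}.
\]
Integrating by parts on each side of $\eta_*$, with the derivative falling on $\am$, we get
\[
\Big|\int_Je^{i\Psi/h}\am\chi(d/\mu)\,d\eta_2\Big|\lesssim\am_*\Big(\frac h\mu\Big)^{1/2}+h^{-C\delta_0}\frac h\mu\log\frac1h\lesssim\am_*\Big(\frac h\mu\Big)^{1/2}.
\]
The last step uses $h/\mu\le h^{1/2}$ and $\am_*\gtrsim h^{C\delta_0}$. Summing over the intervals gives \eqref{Linf}, and Proposition~\ref{key} is proved. \qed

\section{Strichartz estimates}\label{sec:str}

We now prove Theorem~\ref{main}, organizing the argument as in \cite[\S4]{MMTT}. By Sobolev embedding we may assume that both pairs are sharp. Let $\|u\|_S^2$ be the left side of \eqref{mainest}, and let $\|f\|_{S^*}=\|f\|_{L^{p_2'}\dot H^{\rho_2,q_2'}}$. The theorem is a consequence of the next two propositions.

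\begin{proposition}\label{apriori}
If $u$ vanishes for $t<0$ and $\Box_gu$ is supported in $\{r\le r_1\}$, then
\[
\|u\|_S\lesssim\|u\|_{LE}+\|\Box_gu\|_{LE^*}.
\]
\end{proposition}

\begin{proposition}\label{param}
Given Cauchy data of energy $E_0$ and $f\in S^*$, there is a function $u^\flat$ with these data such that $\Box_gu^\flat-f$ is supported in $\{r\le r_1\}$ and, when extended by zero to $t<0$, satisfies
\[
\|u^\flat\|_S+\|\Box_gu^\flat-f\|_{LE^*}\lesssim E_0^{1/2}+\|f\|_{S^*}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
The difference $u-u^\flat$ is the forward solution with source $f-\Box_gu^\flat$. Theorem~\ref{thm:le} bounds it in $LE$, and then Proposition~\ref{apriori} bounds it in $S$.
\end{proof}

To prove the propositions we use a radial partition of unity $1=\chi_{c}+\chi_{ps}+\chi_\infty$. Here $\chi_{ps}=1$ near $I_0$ and is supported in the interior of $I$, while $\chi_\infty=1$ for $r\ge r_1/2$ and is supported in $\{r>r_1/4\}$. Since $0\le\rho<3/q'$ for sharp pairs, cutoffs are bounded on $\dot H^{-\rho,q}$ and $\dot H^{\rho,q'}$. For the same reason, homogeneous and inhomogeneous norms are equivalent on bounded sets.

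We need two known results. The first is the local theory: \eqref{mainest} holds on bounded regions of space-time \cite{MSS}. The flux through $\Sigma^+$ is included, by the energy inequality and \cite{CK}.

The second concerns infinity. If $r_1$ is large, then $g$ agrees on $\{r>r_1/8\}$ with a metric $\tilde g$ on $\R\times\R^3$ which is a small long range perturbation of the Minkowski metric in the sense of \cite{MT}. If $\Box_{\tilde g}\psi=f+e$ with $e$ supported in $\{r\le r_1\}$, then
\begin{equation}\label{MTest}
\|\psi\|_S+\|\psi\|_{H^1(\R^+\times\{r\le r_1\})}\lesssim\|\nabla\psi(0)\|_{L^2}+\|f\|_{S^*}+\|e\|_{L^2}.
\end{equation}
This is \cite[Theorem 6]{MT}, except for the $L^2$ norm of $\psi$ itself. That term is estimated at the end of \cite[\S4]{MMTT}, by an argument which applies to all Strichartz pairs.

Near the trapped set we use Littlewood--Paley decompositions over dyadic $h\le1$. We omit the $O(h^\infty)$ remainders and the finitely many low frequencies, which are controlled by the energy bound and Sobolev embedding.

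\begin{proof}[Proof of Proposition~\ref{apriori}]
Let $\mathcal N$ be the right side. The commutators of $\Box_g$ with the cutoffs are supported in $\{r\le r_1,\ r\notin I_0\}$, so they are $O(\mathcal N)$ in $L^2$.

{\bf I. Away from the trapped set.} For $\chi_\infty u$ we apply \eqref{MTest}. The function $\chi_cu$ is $O(\mathcal N)$ in $H^1$, and $\Box_g(\chi_cu)$ is $O(\mathcal N)$ in $L^2$. We partition it on the unit time scale, apply the local theory, and sum using $p_1\ge2$.

{\bf II. Near the trapped set.} Let $\psi=\Delta^{1/4}\chi_{ps}u$. Then $L\psi=f_0+f_1$, with $f_0,f_1$ as in the definition of $LE^*$ and of size $O(\mathcal N)$. Let $v$ be the corresponding solution of \eqref{system}, so that $\|m(D_t)^{-1}v\|_{L^2}\lesssim\mathcal N$. Write $v=\sum v_h$ with $v_h=S_hv$, where the symbol of $S_h$ is a bump function of $h\Lambda$. Then $[P,S_h]$ has order $-1$. We claim that
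\begin{equation}\label{logsum}
\sum_hT_h^{-1}\|v_h\|_{L^2}^2\lesssim\mathcal N^2 .
\end{equation}
For time frequencies $|\tau|\le h^{-2}$ this is clear, since $m(\tau)^2\lesssim T_h$. For $|\tau|>h^{-2}$, the equation \eqref{system} gives
\[
\|\hat v_h(\tau)\|\lesssim|\tau|^{-1}\big(h^{-1}\|\hat v(\tau)\|+\|\widehat{L\psi}(\tau)\|\big)\lesssim h^{1/2}\big(m(\tau)^{-1}\|\hat v(\tau)\|+\|\widehat{L\psi}(\tau)\|\big),
\]
which is summable. This proves \eqref{logsum}. In particular $v\in L^2H^{-1/2}$, so $e_h=([P,S_h]+S_h\mathcal R)v$ satisfies $\|e_h\|_{L^2}\lesssim h^{1/2}\mathcal N$.

Let $\chi_J(t)$ be a partition of unity subordinate to intervals $J$ of length $T_h$, with $|\chi_J'|\lesssim T_h^{-1}$. Then
\[
(D_t+P)\chi_Jv_h=\chi_JS_h\Theta f_0+\chi_J(S_h\Theta f_1+e_h)+(D_t\chi_J)v_h .
\]
The first term has the form $B\chi_J\tilde S_hf_0$, where $\tilde S_h$ is a slightly wider frequency cutoff. We place the other terms in $L^1L^2$. By \eqref{duhamel},
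\begin{multline*}
\|\chi_Jv_h\|_{L^\infty L^2}^2+h^{2\rho_1}\|A\chi_Jv_h\|^2_{L^{p_1}L^{q_1}}\\
\lesssim\|\tilde S_hf_0\|^2_{L^2(J)}+T_h\|S_h\Theta f_1+e_h\|^2_{L^2(J)}+T_h^{-1}\|v_h\|^2_{L^2(J)}.
\end{multline*}
The sum of the right sides over $J$ and $h$ is $O(\mathcal N^2)$, by \eqref{logsum} and the bound on $m(D_z)f_1$. Now $\nabla\psi$ is supported in the interior of $\{r\in I\}$ and is obtained from $v$ by an operator of order zero. Since $p_1,q_1\ge2$ and $q_1<\infty$, the Littlewood--Paley inequality gives $\|\psi\|_S\lesssim\mathcal N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{param}]
Split the data using $\chi_\infty$ and Hardy's inequality. For the compactly supported part, solve the homogeneous equation for a short time and cut off in time. The error belongs to $L^1L^2$, so it is a source corresponding to the pair $(0,\infty,2)$. Hence we may assume that the data are supported in $\{r>r_1/4\}$. We split $f$ using the partition of unity.

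{\bf I. Away from the trapped set.} Solve the equation for $\tilde g$ with the given data and the source $\chi_\infty f$. Multiply the solution by a cutoff supported in $\{r>r_1/8\}$ and equal to $1$ for $r\ge r_1/4$. By \eqref{MTest} the result is bounded in $S$, and the error is bounded in $L^2$.

Next split $\chi_cf$ into pieces supported in short time intervals. Solve forward for each piece and cut off shortly after its support. If the intervals are short enough, finite speed of propagation keeps these solutions in $\{r\le r_1,\ r\notin I_0\}$. The local theory bounds them in $S$ and their errors in $L^2$. The bounds can be added because $p_2'\le2\le p_1$.

{\bf II. Near the trapped set.} Let $\tilde f=\Delta^{1/4}\varrho^2\chi_{ps}f$. Choose radial cutoffs $\chi_1,\chi_2$ supported in the interior of $I$, with $\chi_1=1$ near $\supp\chi_{ps}$ and $\chi_2=1$ near $\supp\chi_1$. Using a standard Littlewood--Paley decomposition $S_h$, write
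\[
\tilde f=\sum_{h,J}f_{h,J},\qquad f_{h,J}=1_J\chi_1S_h\tilde f,
\]
where the intervals $J$ have length $T_h/3$ and partition $[0,\infty)$. Put $n_{h,J}=h^{-\rho_2}\|1_JS_h\tilde f\|_{L^{p_2'}L^{q_2'}}$. Since $p_2'\le2$ and $1<q_2'\le2$, we have $\sum n_{h,J}^2\lesssim\|f\|_{S^*}^2$.

Let $\psi_{h,J}$ be the forward solution of $L\psi_{h,J}=f_{h,J}$. Let $\chi_J(t)$ equal $1$ up to the end of $J$ and vanish a time $T_h/3$ later, with $|\chi_J^{(j)}|\lesssim T_h^{-j}$. Our parametrix is $\Delta^{-1/4}\psi$, where
\[
\psi=\sum_{h,J}\chi_2\chi_J\psi_{h,J}.
\]
It satisfies $L\psi-\tilde f=e_0+e_1$, with
\[
e_0=\sum_{h,J}\chi_J[L,\chi_2]\psi_{h,J},\qquad e_1=\sum_{h,J}\chi_2[L,\chi_J]\psi_{h,J}.
\]

Write the half waves of $\psi_{h,J}$ as $v^0+v^1$, where $v^0$ is the forward solution of $(D_t+P)v^0=\Theta f_{h,J}$. Since $\Lambda$ is conserved, \eqref{egorov} shows that $v^0$ remains at frequency $\approx h^{-1}$ on $\supp\chi_J$. On this time interval \eqref{duhamel} gives
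\begin{equation}\label{v0}
\|v^0\|_{L^\infty L^2}+h^{\rho_1}\|Av^0\|_{L^{p_1}L^{q_1}}+\|Bv^0\|_{L^2L^2}\lesssim n_{h,J}.
\end{equation}
The remainder solves $(D_t+P-\mathcal R)v^1=\mathcal Rv^0$. For small $\delta_0$, Gronwall's inequality yields
\begin{equation}\label{v1}
\|v^1\|_{L^\infty H^{3/4}}\lesssim T_he^{CT_h}h^{1/4}n_{h,J}\lesssim h^{1/5}n_{h,J}.
\end{equation}

For fixed $h$ the terms of $\psi$ have bounded overlap in time. The contributions of $v^0$ are summed in $h$ by the Littlewood--Paley inequality. Those of $v^1$ are summed geometrically, using $H^{3/4}\subset H^{-\rho_1,q_1}$. This bounds $\|\psi\|_S$. It also bounds $\|e_0\|_{L^2}$, because $e_0$ is supported outside $I_0$, where the third term of \eqref{v0} applies.

It remains to consider $e_1$. The contribution of $v^0$ to its $(h,J)$ term has $L^2$ norm $O(T_h^{-1/2}n_{h,J})$. On $\supp\chi_J'$ we have $D_tv^0=-Pv^0$, so each derivative in time or space costs $O(h^{-1})$. The weights $m(D_t)$ and $m(D_z)$ therefore cost $O(T_h^{1/2})$. The contribution of $v^1$ is $O(h^{1/5}n_{h,J})$ in $L^2H^{3/4}\cap H^1H^{-1/4}$, by \eqref{v1} and the equation. This space controls both weights. Altogether
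\[
\|m(D_t)e_1\|_{L^2}^2+\|m(D_z)e_1\|_{L^2}^2\lesssim\sum_{h,J}n_{h,J}^2\lesssim\|f\|_{S^*}^2,
\]
which completes the proof.
\end{proof}

\section{The extremal case and the critical NLW}\label{sec:last}

\begin{proof}[Proof of Proposition~\ref{extremal}]
We use the nearly critical geodesics familiar from \cite{BSW}. Let $a=M$, and consider the equatorial null geodesic with $\tau=-1$ and $\Phi=b\in(2M,3M)$. Then $K=(b-M)^2$ and
\[
\Delta^2\xi_r^2=W^2-\Delta K=r(r+M-b)\big(r^2+(r-2M)(b-M)\big).
\]
This is positive for $r>b-M$ and has a simple zero at $r=b-M$. The geodesic which moves inward from $r=4M$ therefore turns at $r=b-M$, at a finite time $T_b$. Its initial covector is bounded uniformly in $b$.

At the turning point $\xi_r=0$. For $b$ close to $2M$, the $dr$ component of the covector in the coordinates which are regular at the horizon is then $\tau-W/\Delta$, and
\[
\frac{|W|}\Delta=\frac{b-M}{b-2M}\to\infty\qquad\text{as }b\to2M.
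\]
By \cite{Sb} there are Gaussian beams supported near this segment, with $\Box_gu$ bounded in $L^2$ and initial energy tending to infinity, whose energy varies in proportion to the length of the covector. The energy inequality on $[0,T_b]$ allows us to correct them to exact solutions. These satisfy $E[u](T_b)\gtrsim(b-2M)^{-1}E[u](0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nlw}]
Apply Theorem~\ref{main} with the pairs $(1,5,10)$ and $(0,\infty,2)$. It gives
\[
\|u\|_{L^5L^{10}}\lesssim E[u](0)^{1/2}+\|\Box_gu\|_{L^1L^2}.
\]
Since $\|u^5-\tilde u^5\|_{L^1L^2}\lesssim(\|u\|_{L^5L^{10}}+\|\tilde u\|_{L^5L^{10}})^4\|u-\tilde u\|_{L^5L^{10}}$, the contraction principle produces a solution for small data. The same inequality on short time intervals gives uniqueness. Finally $\|u^5\|_{L^1L^2}\lesssim E[u](0)^{5/2}$, so Theorem~\ref{main} yields the remaining bounds.
\end{proof}

\begin{thebibliography}{99}

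\bibitem{BSW} M. Ba\~nados, J. Silk and S. M. West, \emph{Kerr black holes as particle accelerators to arbitrarily high energy}, Phys. Rev. Lett. 103 (2009), 111102.

\bibitem{BR} A. Bouzouina and D. Robert, \emph{Uniform semiclassical estimates for the propagation of quantum observables}, Duke Math. J. 111 (2002), 223--252.

\bibitem{BGH} N. Burq, C. Guillarmou and A. Hassell, \emph{Strichartz estimates without loss on manifolds with hyperbolic trapped geodesics}, Geom. Funct. Anal. 20 (2010), 627--656.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001), 409--425.

\bibitem{DHRT} M. Dafermos, G. Holzegel, I. Rodnianski and M. Taylor, \emph{Quasilinear wave equations on asymptotically flat spacetimes with applications to Kerr black holes}, Anal. PDE 19 (2026), 909--1028; arXiv:2212.14093.

\bibitem{DRSR} M. Dafermos, I. Rodnianski and Y. Shlapentokh-Rothman, \emph{Decay for solutions of the wave equation on Kerr exterior spacetimes III: The full subextremal case $|a|<M$}, Ann. of Math. 183 (2016), 787--913.

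\bibitem{Dy} S. Dyatlov, \emph{Asymptotics of linear waves and resonances with applications to black holes}, Comm. Math. Phys. 335 (2015), 1445--1485.

\bibitem{HK} L. He and S. Klainerman, \emph{A physical space derivation of Morawetz-Energy estimates in Kerr spacetimes with large angular momentum}, arXiv:2607.08958.

\bibitem{HSTZ} X. Huang, C. D. Sogge, Z. Tao and Z. Zhang, \emph{Lossless Strichartz and spectral projection estimates on unbounded manifolds}, arXiv:2504.07238.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.

\bibitem{La} D. Lafontaine, \emph{Strichartz estimates without loss outside many strictly convex obstacles}, arXiv:1811.12357.

\bibitem{MS} S. Ma and J. Szeftel, \emph{Energy-Morawetz estimates for the wave equation in perturbations of Kerr}, arXiv:2410.02341.

\bibitem{MMTT} J. Marzuola, J. Metcalfe, D. Tataru and M. Tohaneanu, \emph{Strichartz estimates on Schwarzschild black hole backgrounds}, Comm. Math. Phys. 293 (2010), 37--83.

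\bibitem{MT} J. Metcalfe and D. Tataru, \emph{Global parametrices and dispersive estimates for variable coefficient wave equations}, Math. Ann. 353 (2012), 1183--1237.

\bibitem{MSS} G. Mockenhaupt, A. Seeger and C. D. Sogge, \emph{Local smoothing of Fourier integral operators and Carleson--Sj\"olin estimates}, J. Amer. Math. Soc. 6 (1993), 65--130.

\bibitem{Sb} J. Sbierski, \emph{Characterisation of the energy of Gaussian beams on Lorentzian manifolds: with applications to black hole spacetimes}, Anal. PDE 8 (2015), 1379--1420.

\bibitem{Sh} L. P. Shilnikov, \emph{On a Poincar\'e--Birkhoff problem}, Math. USSR-Sb. 3 (1967), 353--371.

\bibitem{TT} D. Tataru and M. Tohaneanu, \emph{A local energy estimate on Kerr black hole backgrounds}, Int. Math. Res. Not. (2011), 248--292.

\bibitem{To} M. Tohaneanu, \emph{Strichartz estimates on Kerr black hole backgrounds}, Trans. Amer. Math. Soc. 364 (2012), 689--702.

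\bibitem{WZ} J. Wunsch and M. Zworski, \emph{Resolvent estimates for normally hyperbolic trapped sets}, Ann. Henri Poincar\'e 12 (2011), 1349--1385.

\bibitem{Yo} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987), 285--300.

\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
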